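\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\bar}{\overline}

\begin{document}

\title{Universality and knotted nodal sets for Bianchi newforms}
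\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an imaginary quadratic field and let $\varphi$ be a Maass newform over $E$ of fixed level, trivial character and large frequency $t$. We prove that any prescribed real solution of the Helmholtz equation on $\RR^3$ is approximated by a multiple of $\varphi$, at the scale of the wavelength, in at least $t^{1+\delta}$ disjoint balls. In particular the number of nodal domains tends to infinity along the whole sequence of newforms, and every closed surface in $\RR^3$, however knotted, occurs in the nodal set of all but finitely many of them. For newforms whose nebentypus has order at least three we prove the same for complex solutions, and deduce that every knot and link occurs among their nodal lines.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\varphi$ be a square integrable Laplace eigenfunction on a hyperbolic manifold of finite volume. Berry's conjecture \cite{Berry77} predicts that when the eigenvalue is large, $\varphi$ looks at the scale of its wavelength like a Gaussian random solution of the Helmholtz equation $\Delta h+h=0$. The nodal set of this random wave is well understood. Its nodal domains have positive density \cite{NS}, as predicted in the plane by Bogomolny and Schmit \cite{BS}, and every possible topological type of compact component occurs \cite{SW}, \cite{CS}. For complex waves in dimension three the nodal set is a union of curves, and the experiments of Taylor and Dennis \cite{TD} suggest that at high energy some of them should be knotted.

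Much less is known about actual eigenfunctions. Even the question of whether the number of nodal domains is unbounded is open in general \cite[\S 5]{Zel}. In negative curvature the published lower bounds are for surfaces: one counts sign changes on the fixed curve of a reflection and applies Euler's formula. See \cite{GRS}, \cite{JZ1}, \cite{JJ}, and \cite{Zenz} for recent quantitative work. This argument has no analogue in dimension three, where Jung and Zelditch \cite{JZ2} have found circle bundles on which almost every eigenfunction has exactly two nodal domains. In this paper we settle the question, and the corresponding questions about topology and knotting, for newforms on Bianchi manifolds.

\subsection{Newforms}

Let $E\subset\CC$ be an imaginary quadratic field with ring of integers $\OO$ and let $\nn\subseteq\OO$ be a nonzero ideal. Let $\Gamma_1(\nn)\le\GL_2(\OO)$ be the group of matrices whose bottom row is congruent to $(0,1)$ modulo $\nn$, and set
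$$
\HH^3:=\{(x,y):x\in\CC,\ y>0\}\quad\textrm{and}\quad M:=\Gamma_1(\nn)\backslash\HH^3.
$$
Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_E)$ of conductor $\nn$ that is spherical at infinity and has central character $\chi$ of finite order. The restriction of its new vector to $\GL_2(\CC)$ is a nonzero function $\varphi$ on $M$ satisfying
$$
\Delta_{\HH^3}\varphi+(1+t^2)\varphi=0.
$$
We call $\varphi$ a \textbf{newform} of level $\nn$ and \textbf{frequency} $t$. Discarding finitely many newforms, we take $t>0$.

We view $\chi$ as a character of the ray class group modulo $\nn$. We say that $\varphi$ is of \textbf{type} $\RR$ if $\chi$ is trivial; it can then be normalized to be real valued. We say that it is of \textbf{type} $\CC$ if its nebentypus, the restriction of $\chi$ to principal ideals, has order at least $3$. If $E$ has class number one and $\nn=\OO$, then the newforms are all of type $\RR$, and together with the constant function they form an orthogonal basis of the discrete spectrum of $L^2(M)$.

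\subsection{The main theorem}

Let $B_R\subset\RR^3=\CC\times\RR$ be the closed ball of radius $R$ about the origin. For $p=(x,y)\in\HH^3$ we magnify $\varphi$ near $p$ by setting
\begin{align}\label{magnify}
\varphi_p(\xi):=\varphi\left(p+\tfrac{y}{t}\xi\right).
\end{align}
The set $p+\frac ytB_R$ is a hyperbolic ball of radius asymptotic to $R/t$.

\begin{thm}\label{thm-main}
Let $\KK$ be $\RR$ or $\CC$, let $h:\RR^3\to\KK$ be a solution of $\Delta h+h=0$, let $R,\varepsilon>0$ and let $\ell\in\ZZ_{\ge0}$. There are constants $\delta,t_0>0$, depending only on these data and on $E$ and $\nn$, with the following property.

For every newform $\varphi$ of level $\nn$, type $\KK$ and frequency $t\ge t_0$ there are at least $t^{1+\delta}$ points $p=(x,y)\in\HH^3$, and numbers $c_p\in\RR^\times$, such that
$$
\|c_p\varphi_p-h\|_{C^\ell(B_R)}<\varepsilon
$$
and the balls $p+\frac ytB_R$ are mapped injectively onto pairwise disjoint subsets of $M$.
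\end{thm}

\noindent The theorem is unconditional and involves no averaging over $\varphi$. The space $M$ is an orbifold, but the balls avoid its singular locus. The theorem and the corollaries below therefore hold also for the pullback of $\varphi$ to any finite manifold cover.

Approximation of arbitrary Helmholtz solutions by eigenfunctions is known as inverse localization. It was established for the harmonic oscillator by Enciso, Hartley and Peralta-Salas \cite{EHP}, in answer to a question of Berry on knotted zeros \cite{Berry01}, and for the round sphere and the standard torus by Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT}. In those settings the eigenspaces are large and one builds a suitable element of them. In Theorem \ref{thm-main} the eigenfunction is given, and only the point $p$ can be chosen.

\subsection{Applications}

\begin{cor}\label{cor-surf}
Let $\Sigma\subset\RR^3$ be a smoothly embedded closed connected surface. There is a $\delta>0$ such that every newform of level $\nn$, type $\RR$ and sufficiently large frequency $t$ has at least $t^{1+\delta}$ nodal domains, contained in disjoint embedded balls, whose boundaries are isotopic to $\Sigma$ in the coordinates \eqref{magnify}. In particular the number of nodal domains tends to infinity with $t$.
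\end{cor}

\begin{cor}\label{cor-link}
Let $\mathcal{L}\subset\RR^3$ be a smooth link. There is a $\delta>0$ such that for every newform of level $\nn$, type $\CC$ and sufficiently large frequency $t$ there are at least $t^{1+\delta}$ disjoint embedded balls, in each of which a union of components of the zero set is isotopic to $\mathcal{L}$.
\end{cor}

We know of no earlier example of a hyperbolic manifold or orbifold of finite volume and dimension at least three on which the number of nodal domains was shown to tend to infinity along a full basis of eigenfunctions.

\begin{rem}
The random wave model predicts that these counts have order $t^3$, which is the order of Courant's upper bound. We do not prove this. Our $\delta$ is small, and the balls lie in the cusp at height $t^{1-\delta'}$ for a small $\delta'>0$, so we obtain nothing in a fixed compact set.
\end{rem}

\subsection{Outline}

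Conventions are fixed in \S\ref{sec-conv}. In \S\ref{sec-Whitt} we use the Whittaker expansion, whose coefficients are Hecke eigenvalues, to write $\varphi$ high in the cusp as a sum of plane waves indexed by $\mu\in\OO$. As the base point moves vertically the waves with $|\mu|^2=n$ acquire a common phase, and the phases for different $n$ behave independently. The view of this expansion as a random series goes back to Hejhal and Rackner \cite{HR}. Equidistribution of phases under motion of the base point was used to count nodal domains by Bourgain \cite{Bou} on the torus and by Ingremeau \cite{Ing} for distorted plane waves.

There are two obstacles. First, only the Hecke eigenvalues with $|\mu|$ less than a small power of $t$ enter. In this range their distribution is unknown, and a priori the waves could point in too few directions. Second, waves with the same $|\mu|$ are not independent, and could cancel. We overcome these in \S\ref{sec-nondeg}. The first is handled by the Hecke recurrence at one split prime, which rotates the directions through an irrational angle. The second is handled by an incidence argument and the Cauchy--Binet formula.

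In \S\ref{sec-phases} we build a polynomial weight that singles out the heights at which the phases lean in a prescribed direction, in the spirit of the resonance method \cite{Sound}. Theorem \ref{thm-main} and its corollaries are proved in \S\ref{sec-constr}.

\section{Conventions}\label{sec-conv}

We identify $\CC$ with $\RR^2$ and write $\langle\mu,x\rangle:=\Re(\bar\mu x)$. For $z\in\CC$ and $\alpha\in\ZZ_{\ge0}^2$ we write $z^\alpha:=(\Re z)^{\alpha_1}(\Im z)^{\alpha_2}$. Let
$$
\TT:=\CC/\{x:\langle\mu,x\rangle\in2\pi\ZZ\textrm{ for all }\mu\in\OO\},
$$
with its Haar probability measure. Proportions of intervals refer to Lebesgue measure. We use repeatedly that the number of $\mu\in\OO$ with $|\mu|^2=n$ is at most $n^{o(1)}$.

The norm $\|\cdot\|$ is that of $L^2(B_{R+1},\CC)$, regarded as a real Hilbert space. Euclidean and Hilbert--Schmidt norms are denoted by $|\cdot|$. For a Hermitian matrix $G$ we write $G\ge b$ if all its eigenvalues are at least $b$. Constants may depend on $E$, $\nn$ and $R$, but never on the newform. Since there are finitely many possible $\chi$, we fix one.

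\section{Whittaker expansions}\label{sec-Whitt}

\subsection{Generalities}

The different of $E$ is principal. Hence, after scaling $\varphi$ and applying an isometry of $\HH^3$ that is a Euclidean similarity, the Whittaker expansion of the new vector \cite{JL}, \cite{Cas} reads
\begin{align}\label{Wh-exp}
\varphi(x,y)=\sum_{0\ne\mu\in\OO}a(\mu)\,yK_{it}(|\mu|y)\,e^{i\langle\mu,x\rangle}.
\end{align}
Here $a(\mu)$ is the coefficient of the ideal $\mu\OO$ in $L(s,\pi)$. The change of coordinates composes each $\varphi_p$ with a fixed orthogonal map, so it does not affect the theorem.

One has $a(1)=1$, $a(-\mu)=a(\mu)$, and $a(\mu\nu)=a(\mu)a(\nu)$ if $\mu\OO+\nu\OO=\OO$. In type $\RR$ all the $a(\mu)$ are real. If $\varpi\in\OO$ generates a prime ideal not dividing $\nn$ then
\begin{align}\label{Hecke}
a(\varpi^{j+1})=a(\varpi)a(\varpi^j)-\chi(\varpi)a(\varpi^{j-1})\quad\textrm{and}\quad a(\varpi)=\chi(\varpi)\bar{a(\varpi)}
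\end{align}
for $j\ge1$. The bound $7/64$ of Blomer and Brumley \cite{BB} towards the Ramanujan conjecture gives, uniformly in $\varphi$,
\begin{align}\label{BB}
|a(\mu)|\le|\mu|^{7/32+o(1)}.
\end{align}

Set
$$
S(X):=\sum_{0<|\mu|\le X}|a(\mu)|^2.
$$
By \eqref{Hecke} one of $a(\varpi)$, $a(\varpi^2)$ has absolute value at least $\frac12$; this is the observation behind the amplifier of \cite{IS}. There are $\gg X/\log X$ principal prime ideals of norm at most $X$ when $X$ is large. Together with \eqref{BB} this shows that for $X\ge2$
\begin{align}\label{S-bounds}
X/\log X\ll S(X)\ll X^{5/2}.
\end{align}

\subsection{The choice of a scale}

We say that $N\ge2$ is \textbf{regular} for $\varphi$ if
\begin{align}\label{regular}
S(N/2)\le2^{-1/2}S(N)\quad\textrm{and}\quad S(XN)\le8X^3S(N)\textrm{ for all }X\ge1.
\end{align}

\begin{lem}\label{lem-scale}
If $X_0$ is a sufficiently large power of $2$, then every newform has a regular $N$ with $X_0^{1/5}\le N\le X_0^5$.
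\end{lem}

\begin{proof}
Let $g(X):=X^{1/2}+X^3X_0^{-5/2}$. By \eqref{S-bounds} the ratio $S/g$ attains a maximum on $\{1,2,4,\dots\}$, say at $N$, and
$$
\frac{X_0^{1/2}}{\log X_0}\ll\frac{S(X_0)}{g(X_0)}\le\frac{S(N)}{g(N)}\ll\min\left(N^2,X_0^{5/2}N^{-1/2}\right).
$$
This gives the bounds on $N$. Since $2^{1/2}\le g(2X)/g(X)\le8$, maximality gives $S(N/2)\le2^{-1/2}S(N)$ and $S(2^jN)\le8^jS(N)$ for $j\ge0$. These imply \eqref{regular}.
\end{proof}

From now on $N$ denotes a regular scale for $\varphi$.

\subsection{The expansion along a vertical segment}

For $z\in\CC$ with $|z|<1$ and $\xi=(\xi',\xi_3)\in\CC\times\RR$ let
\begin{align}\label{wave}
W(z,\xi):=(1-|z|^2)^{-1/4}\exp\left(i\langle z,\xi'\rangle+i\sqrt{1-|z|^2}\,\xi_3\right).
\end{align}
As a function of $\xi$ this is a plane wave solving the Helmholtz equation. For $\rho\ge2$ let $I_\rho$ be the set of positive integers $n<\rho^2$, and put $\kappa_n:=(1-n/\rho^2)^{1/2}$. For $x\in\TT$ define an $\RR$-linear map $\FF_{x,\rho}:\CC^{I_\rho}\to L^2(B_{R+1},\CC)$ by
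\begin{align}\label{F-def}
(\FF_{x,\rho}w)(\xi):=S(N)^{-1/2}\sum_{0<|\mu|<\rho}a(\mu)\Re\left(w_{|\mu|^2}\,e^{i\langle\mu,x\rangle}\,W(\mu/\rho,\xi)\right).
\end{align}
We call $\rho$ \textbf{admissible} if the fractional part of $\rho^2$ lies in $[\frac13,\frac23]$.

\begin{prop}\label{prop-local}
Let $\rho\le t^{1/100}$ be admissible and let $t$ be large. There are real numbers $c>0$ and $\beta_n$, $n\in I_\rho$, such that with
\begin{align}\label{flow}
Z(\tau):=\left(e^{i(\beta_n+\kappa_n\tau)}\right)_{n\in I_\rho}\quad\textrm{and}\quad p=\left(x,\frac{t+\tau}{\rho}\right)
\end{align}
one has
$$
\|c\varphi_p-\FF_{x,\rho}Z(\tau)\|\ll\rho^{C}t^{-1/2}
$$
for all $x\in\TT$ and $0\le\tau\le t^{1/4}$. Here $C$ is an absolute constant.
\end{prop}

\begin{proof}
Put $H(v):=\left|\int_1^v|1-r^2|^{1/2}\,dr/r\right|$ and $k(v):=(t/2\pi)^{1/2}e^{\pi t/2}K_{it}(tv)$. The uniform asymptotics of the Bessel function (\cite{Bal}, see also \cite[\S 3]{GRS}) give
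\begin{align*}
k(v)&=(1-v^2)^{-1/4}\left(\cos\left(tH(v)-\tfrac\pi4\right)+O\left(t^{-1}(1-v)^{-3/2}\right)\right)&&\textrm{for }0<v<1,\\
k(v)&\ll(v^2-1)^{-1/4}e^{-tH(v)}&&\textrm{for }v>1.
\end{align*}
In $\varphi_p(\xi)$ the series \eqref{Wh-exp} is evaluated at
$$
\left(x+\frac{(1+\tau/t)\xi'}{\rho},\ \frac{t+\sigma}{\rho}\right),\quad\textrm{where }\sigma:=\tau+\xi_3+\frac{\tau\xi_3}{t}.
$$
Thus the term indexed by $\mu$ involves $k(v)$ with $v=(1+\sigma/t)|\mu|/\rho$. Admissibility implies $|v-1|\gg\rho^{-2}$. For $|\mu|>\rho$ it follows that $tH(v)\gg t\rho^{-4}|\mu|$, so these terms are negligible by \eqref{BB}.

For $n=|\mu|^2<\rho^2$ we use $vH'(v)=-(1-v^2)^{1/2}$ and Taylor's formula. Since $\sigma^2/t\ll t^{-1/2}$ we obtain
$$
k(v)=\kappa_n^{-1/2}\cos\left(\beta_n+\kappa_n(\tau+\xi_3)\right)+O\left(\rho^{O(1)}t^{-1/2}\right),
$$
where $\beta_n:=\frac\pi4-tH(\sqrt n/\rho)$. With an error of the same size we may drop the factor $1+\tau/t$ in the horizontal coordinate and replace the factor $y$ in \eqref{Wh-exp} by $t/\rho$. Finally we pair $\mu$ with $-\mu$ and apply the identity
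$$
(e^{i\theta}+e^{-i\theta})\cos\theta'=\cos(\theta'+\theta)+\cos(\theta'-\theta).
$$
The result is a positive multiple of \eqref{F-def} with $w=Z(\tau)$. As $S(N)\ge1$, the error is as stated.
\end{proof}

\section{Nondegeneracy}\label{sec-nondeg}

Throughout this section we fix an integer $D\ge0$. Let $\mathcal{P}$ be the real vector space of $\KK$-valued polynomials of degree at most $D$ on $\CC=\RR^2$. We give it the orthonormal basis consisting of the $z^\alpha$ with $|\alpha|\le D$ and, if $\KK=\CC$, the $iz^\alpha$. The main result is Corollary \ref{cor-Gram}.

\subsection{Rotation by a split prime}

Fix $\varpi\in\OO$ generating a prime ideal that is split over $\QQ$ and prime to $\nn$. In type $\CC$ we require in addition that $\chi(\varpi)^2\ne1$. This is possible because every ray class contains infinitely many split primes. Since $\varpi\OO\ne\bar\varpi\OO$, the number $\varpi/|\varpi|$ is not a root of unity.

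Let $q$ be the order of $\chi(\varpi)$ and let $\eta$ be a square root of $\chi(\varpi)$. Thus $q=1$ in type $\RR$ and $q\ge3$ in type $\CC$. By \eqref{Hecke} and induction $a(\varpi^j)\in\eta^j\RR$. Hence if $a(\mu)\ne0$ then
\begin{align}\label{phase}
a(\varpi^j\mu)\in\eta^ja(\mu)\RR.
\end{align}
The sequence $a(\varpi^j\mu)$, $j\ge0$, satisfies the recurrence \eqref{Hecke}. Running it backwards we obtain, for a constant $C_0\ge1$,
\begin{align}\label{backwards}
|a(\mu)|\le C_0^{\,j}\max\left(|a(\varpi^j\mu)|,|a(\varpi^{j+1}\mu)|\right).
\end{align}

\begin{lem}\label{lem-spiral}
There are $J\ge1$ and $b_0>0$ with the following property. For all $P\in\mathcal{P}$ of norm $1$, all $z\in\CC$ with $\frac12\le|z|\le1$ and all $\zeta\in\KK$ with $|\zeta|=1$, there is a $j$ with $0\le j<J$ such that
$$
\left|\Re\left(\bar{\eta^{j'}\zeta}\,P(\pm\varpi^{j'}z)\right)\right|\ge b_0
$$
for both $j'\in\{j,j+1\}$ and both signs.
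\end{lem}

\begin{proof}
By compactness it is enough to find, for each $(P,z,\zeta)$, a $j\ge0$ for which these four numbers are nonzero. Let $P_0\ne0$ be the homogeneous part of $P$ of highest degree and put $f_j:=\Re(\bar{\eta^j\zeta}P_0)$. Up to sign $f_j$ depends only on $j$ modulo $q$.

In type $\RR$ no $f_j$ is zero. In type $\CC$ the numbers $\eta^j$, $0\le j<q$, are pairwise linearly independent over $\RR$, so $f_j=0$ for at most one class modulo $q$. As $q\ge3$, in either type there is a $j_0$ with $f_{j_0}\ne0$ and $f_{j_0+1}\ne0$.

Choose a unit vector $z_0$ with $f_{j_0}(z_0)f_{j_0+1}(\varpi z_0)\ne0$. There is a sequence of $j\equiv j_0\pmod q$ tending to infinity along which the direction of $\varpi^jz$ tends to $z_0$. For large $j$ in this sequence the contribution of $P_0$ dominates that of the lower order terms in each of the four numbers, so they are nonzero.
\end{proof}

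Set $\Lambda:=|\varpi|^J$. We call $\mathcal{A}\subseteq\OO$ a \textbf{half set} if it contains at least one of $\mu,-\mu$ for every $\mu\ne0$.

\begin{prop}\label{prop-half}
There is a $b_1>0$ such that for every newform of type $\KK$, every regular $N$, every half set $\mathcal{A}$ and every $P\in\mathcal{P}$ of norm $1$
$$
\sum_{\substack{\mu\in\mathcal{A}\\0<|\mu|\le\Lambda N}}\left(\Re\left(\bar{a(\mu)}P(\mu/N)\right)\right)^2\ge b_1S(N).
$$
\end{prop}

\begin{proof}
Suppose $N/2<|\mu|\le N$ and $a(\mu)\ne0$. Let $j$ be given by Lemma \ref{lem-spiral} for $z=\mu/N$ and $\zeta=a(\mu)/|a(\mu)|$. By \eqref{backwards} there is a $j'\in\{j,j+1\}$ with $|a(\varpi^{j'}\mu)|\ge C_0^{-J}|a(\mu)|$, and one of $\pm\varpi^{j'}\mu$ lies in $\mathcal{A}$. By \eqref{phase} the corresponding term of the sum is at least $b_0^2C_0^{-2J}|a(\mu)|^2$. Each term arises in this way from at most $2(J+1)$ elements $\mu$. It remains to note that $S(N)-S(N/2)\ge(1-2^{-1/2})S(N)$ by \eqref{regular}.
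\end{proof}

\subsection{Lattice points of equal norm}

The next proposition uses nothing about Hecke eigenvalues.

\begin{prop}\label{prop-Gram}
Let $k\ge1$ and $b_1,B>0$. There is a $b_2>0$ such that the following holds for all sufficiently large $X$. Let $u:\OO\to\CC^k$ be supported in $0<|\mu|\le X$, and assume that
\begin{enumerate}
\item $|u(-\mu)|=|u(\mu)|\le X^{-1/4}$ for all $\mu$,
\item $\sum_\mu|u(\mu)|^2\le B$,
\item $\sum_{\mu\in\mathcal{A}}u(\mu)u(\mu)^*\ge b_1$ for every half set $\mathcal{A}$.
\end{enumerate}
Put
\begin{align}\label{Gram}
v_n(x):=\sum_{|\mu|^2=n}u(\mu)e^{i\langle\mu,x\rangle}\quad\textrm{and}\quad G(x):=\sum_nv_n(x)v_n(x)^*.
\end{align}
Then $G(x)\ge b_2$ on a subset of $\TT$ of measure at least $b_2$.
\end{prop}

\begin{proof}
For $0\ne d\in\OO$ let
$$
L_d:=\{z\in\CC:|z-d|=|z|\}\quad\textrm{and}\quad m_d:=\sum_{\mu\in L_d\cap\OO}|u(\mu)|^2.
$$
The lines $L_d$ are distinct, since $d/2$ is the point of $L_d$ nearest to the origin. One has $L_d-d=L_{-d}=-L_d$, and so $m_{-d}=m_d$. A given $\mu$ in the support of $u$ lies on at most $X^{o(1)}$ of the lines, whence $\sum_dm_d\le X^{o(1)}$.

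Call $d$ and $L_d$ \textbf{heavy} if $m_d\ge X^{-1/10}$. There are at most $X^{1/10+o(1)}$ heavy lines, so at most $X^{1/5+o(1)}$ lattice points lie on more than one of them. Discard every circle $|\mu|^2=n$ that contains such a point, replacing $u$ by $0$ on it. This can only decrease $G(x)$. By (1) the sum of $|u(\mu)|^2$ over the discarded circles was at most $X^{-3/10+o(1)}$, so (3) remains true with $b_1/2$ in place of $b_1$. We keep the original numbers $m_d$, and from now on $\mu$ runs over the remaining circles. Each such $\mu$ lies on at most one heavy line.

The Fourier expansion of $G$ is $\sum_dG_de^{i\langle d,x\rangle}$, where
$$
G_0=\sum_\mu u(\mu)u(\mu)^*\quad\textrm{and}\quad G_d=\sum_{\mu\in L_d}u(\mu)u(\mu-d)^*\textrm{ for }d\ne0.
$$
By Cauchy--Schwarz $|G_d|\le m_d$. Let $\widetilde G$ be the part of the expansion in which $d$ is zero or heavy. Then
\begin{align}\label{light}
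\int_\TT|G-\widetilde G|^2dx\le X^{-1/10}\sum_dm_d\le X^{-1/10+o(1)}.
\end{align}

Order $\CC=\RR^2$ lexicographically. Since no $\mu$ lies on two heavy lines, we have $\widetilde G(x)=V(x)V(x)^*$, where the columns of $V(x)$ are
\begin{itemize}
\item the vectors $u(\mu)$, for $\mu$ on no heavy line, and
\item the vectors $u(\mu-d)+u(\mu)e^{i\langle d,x\rangle}$, for $d>0$ heavy and $\mu\in L_d$.
\end{itemize}
In particular $\widetilde G(x)$ is positive semidefinite and has trace at most $2B$.

Let $V_0$ be the constant term of $V$. Its columns are the $u(\mu)$ for which $\mu$ lies on no heavy $L_d$ with $d>0$. These $\mu$, together with the discarded circles, form a half set, so $V_0V_0^*\ge b_1/2$. A nonempty sum of positive elements $d$ is nonzero. Therefore the constant term of each $k\times k$ minor of $V$ is the corresponding minor of $V_0$. The Cauchy--Binet formula and Bessel's inequality now give
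$$
\int_\TT\det\widetilde G(x)\,dx\ge\det(V_0V_0^*)\ge(b_1/2)^k.
$$
As $\det\widetilde G\le(2B)^k$, the determinant is at least $\frac12(b_1/2)^k$ on a set of measure at least $\frac12(b_1/4B)^k$. On that set $\widetilde G(x)\ge\frac12(b_1/2)^k(2B)^{1-k}$. The proposition follows from \eqref{light} and Chebyshev's inequality.
\end{proof}

We apply this with $k=\dim\mathcal{P}$ and $X=\Lambda N$. For $0<|\mu|\le\Lambda N$ let
\begin{align}\label{u-def}
u(\mu):=S(N)^{-1/2}\big((\mu/N)^\alpha\Re a(\mu),\ (\mu/N)^\alpha\Im a(\mu)\big)_{|\alpha|\le D}\in\RR^k,
\end{align}
where the entries involving $\Im a(\mu)$ are omitted in type $\RR$.

\begin{cor}\label{cor-Gram}
There is a $b_2>0$ such that for every newform of type $\KK$ and every sufficiently large regular $N$, the matrix defined by \eqref{Gram} and \eqref{u-def} satisfies $G(x)\ge b_2$ on a set of measure at least $b_2$. Moreover $|v_n(x)|\le N^{-1/5}$ for all $n$ and $x$.
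\end{cor}

\begin{proof}
By \eqref{BB} and \eqref{S-bounds} we have $|u(\mu)|^2\le N^{-9/16+o(1)}$. Since $a$ is even this gives (1), and it also gives the bound on $v_n$. Condition (2) follows from \eqref{regular}. The matrix in (3) is real symmetric, so (3) is Proposition \ref{prop-half}.
\end{proof}

\section{The phases}\label{sec-phases}

In this section we compare the curve $Z(\tau)$ of \eqref{flow} with a random vector $Z=(Z_n)_{n\in I_\rho}$ whose entries are independent and uniform on the unit circle. We write $\EE$ for expectation with respect to $Z$.

\subsection{Linear forms in the frequencies}

\begin{lem}\label{lem-dioph}
For every $m\ge1$ there is a $C(m)$ such that, as $X\to\infty$, all but a proportion $o(1)$ of the $\rho\in[X,2X]$ satisfy
\begin{align}\label{generic}
\Big|\sum_{n\in I_\rho}k_n\kappa_n\Big|\ge\rho^{-C(m)}\quad\textrm{for all integers $k_n$ with }0<\sum_n|k_n|\le m.
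\end{align}
\end{lem}

\noindent We call $\rho$ \textbf{$m$-generic} if \eqref{generic} holds.

\begin{proof}
Fix positive integers $n_1<\dots<n_j<4X^2$ and nonzero integers $k_1,\dots,k_j$ with $\sum|k_i|\le m$. There are $O_m(X^{2m})$ choices. The product
$$
Q(u):=\prod_{\pm}\left(\pm k_1\sqrt{u-n_1}\pm\dots\pm k_j\sqrt{u-n_j}\right)
$$
over all $2^j$ choices of signs is a polynomial in $\ZZ[u]$ of degree at most $2^m$. Each factor is analytic for $u>n_j$ and has unbounded derivative as $u\to n_j$. Hence no factor vanishes identically, and $Q\ne0$.

Suppose that $\rho^2>n_j$ and $|\sum k_i\kappa_{n_i}|<\rho^{-C}$. Then one factor of $Q(\rho^2)$ has absolute value less than $\rho^{1-C}$ and the others at most $2mX$, so
$$
|Q(\rho^2)|\le\gamma:=X^{1-C}(2mX)^{2^m}.
$$
Take $C$ so large that $\gamma<1$. The leading coefficient of $Q$ is a nonzero integer, so $\rho^2$ lies within $\gamma^{2^{-m}}$ of a complex root of $Q$. The set of exceptional values of $\rho^2$ thus has measure $O_m(X^{2m}\gamma^{2^{-m}})$. This is $O(1)$ if $C$ is large enough in terms of $m$.
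\end{proof}

\subsection{A polynomial weight}

\begin{prop}\label{prop-weight}
Let $A\ge1$ and $0<\varepsilon<1$. There are an integer $m$ and constants $\iota,\delta_1,b_3>0$ such that the following holds for large $t$. Let $\rho\le t^{\delta_1}$ be $m$-generic, let $\FF:\CC^{I_\rho}\to L^2(B_{R+1},\CC)$ be $\RR$-linear, and let $w\in\CC^{I_\rho}$. Assume that
$$
\EE\|\FF Z\|^2\le A,\quad A^{-1}\le|w|\le A\quad\textrm{and}\quad\max_n|w_n|\le\iota.
$$
Then for a proportion at least $b_3$ of the $\tau\in[0,t^{1/4}]$ there is a real number $c$ with $0<|c|\le1$ and
$$
\|c\,\FF Z(\tau)-\FF w\|\le\varepsilon.
$$
\end{prop}

\begin{proof}
Regard $\CC^{I_\rho}$ as a real Euclidean space with inner product $(\cdot,\cdot)$. Put
$$
e:=w/|w|,\quad Y:=\sqrt2\,(Z,e)\quad\textrm{and}\quad Z^\perp:=Z-(Z,e)e.
$$
Let $g$ be a unit vector orthogonal to $e$ and let $U:=\sqrt2\,(Z,g)$. Then $Y$ and $U$ are uncorrelated, with mean $0$ and variance $1$. By independence, the joint cumulant of $i\ge1$ copies of $Y$ and $j\ge0$ copies of $U$, where $i+j\ge3$, is
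$$
\ll_{i,j}\sum_n|e_n|^i|g_n|^j\le\max_n|e_n|\le A\iota.
$$
Write $\gamma_r:=1\cdot3\cdots(2r-1)$. Expanding moments in cumulants, we find that $\EE Y^{2r}$ and $\EE Y^{2r}U^2$ are both $\gamma_r+O_r(A\iota)$, uniformly in $g$. The quadratic form $\|\FF\cdot\|^2$ has trace $2\EE\|\FF Z\|^2\le2A$. Diagonalizing its restriction to $e^\perp$ we obtain
$$
\EE\,Y^{2r}\|\FF Z^\perp\|^2\le A\left(\gamma_r+O_r(A\iota)\right).
$$

Put $\theta:=\varepsilon/(\sqrt2A)$, choose $r$ with $\theta^2(2r+1)\ge A+4$, and let
$$
\Psi(Z):=Y^{2r}\left(\theta^2Y^2-1-\|\FF Z^\perp\|^2\right).
$$
Since $\gamma_{r+1}=(2r+1)\gamma_r$, for $\iota$ sufficiently small we have
\begin{align}\label{moments}
\EE\,\Psi\ge2\quad\textrm{and}\quad\EE\,Y^{4r+4}\le\gamma_{2r+2}+1.
\end{align}

Take $m:=4r+4$. Both $\Psi$ and $Y^{4r+4}$ are Laurent polynomials of degree at most $m$ in the $Z_n$, and the absolute values of their coefficients have sum $\ll_{A,m}\rho^{2m}$. By \eqref{generic}, a nonconstant monomial of degree at most $m$ evaluated at $Z(\tau)$ has average $O(\rho^{C(m)}t^{-1/4})$ over $[0,t^{1/4}]$. So if $\delta_1$ is small and $t$ is large, the averages over $\tau$ differ from the expectations in \eqref{moments} by at most $1$.

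Let $b$ be the proportion of $\tau$ with $\Psi(Z(\tau))>0$. As $\Psi\le Y^{2r+2}$, Cauchy--Schwarz gives $1\le b\,(\gamma_{2r+2}+2)$. We take $b_3:=(\gamma_{2r+2}+2)^{-1}$. For these $\tau$ both $1$ and $\|\FF Z(\tau)^\perp\|$ are less than $\theta|Y|$. With $c:=\sqrt2\,|w|/Y$ we have
$$
c\,\FF Z(\tau)=\FF w+c\,\FF Z(\tau)^\perp,
$$
and both $|c|$ and $\|c\,\FF Z(\tau)^\perp\|$ are at most $\sqrt2A\theta=\varepsilon$.
\end{proof}

\section{The construction of the points $p$}\label{sec-constr}

\subsection{The choice of $w$}

Expand \eqref{wave} in a Taylor series at $z=0$:
$$
W(z,\xi)=\sum_\alpha W_\alpha(\xi)z^\alpha.
$$

\begin{lem}\label{lem-dense}
The restriction to $B_{R+1}$ of any solution of $\Delta h+h=0$ on $\RR^3$ lies in the closed complex span of the $W_\alpha$ in $L^2(B_{R+1},\CC)$.
\end{lem}

\begin{proof}
Suppose that $f\in L^2(B_{R+1},\CC)$ satisfies $\int fW_\alpha=0$ for all $\alpha$. The function $\omega\mapsto\int f(\xi)e^{i\omega\cdot\xi}d\xi$ is real analytic on the unit sphere and vanishes to infinite order at $(0,0,1)$. It therefore vanishes on the sphere. Integrating it against a spherical harmonic $Y_l$ of degree $l$ shows that $f$ annihilates $j_l(|\xi|)Y_l(\xi/|\xi|)$, where $j_l$ is the spherical Bessel function. The expansion of $h$ in spherical harmonics consists of such functions, so $\int fh=0$.
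\end{proof}

\begin{prop}\label{prop-w}
Let $h\ne0$ be as in Theorem \ref{thm-main} and let $0<\varepsilon<\|h\|/4$. There are $s,b_4\in(0,1)$ and $A\ge1$ such that the following holds for every newform of type $\KK$ and every sufficiently large regular $N$. For a proportion at least $b_4$ of the pairs $(x,\rho)\in\TT\times[N/s,2N/s]$, the number $\rho$ is admissible, $\EE\|\FF_{x,\rho}Z\|^2\le A$, and there is a $w\in\CC^{I_\rho}$ with
$$
\|\FF_{x,\rho}w-h\|\le2\varepsilon,\quad A^{-1}\le|w|\le A\quad\textrm{and}\quad\max_n|w_n|\le AN^{-1/5}.
$$
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-dense} to $\Re h$ and $\Im h$. We obtain $D$ and $\lambda_\alpha,\lambda'_\alpha\in\CC$, with $\lambda'_\alpha=0$ in type $\RR$, such that
$$
h_0:=\Re\sum_{|\alpha|\le D}\lambda_\alpha W_\alpha+i\Re\sum_{|\alpha|\le D}\lambda'_\alpha W_\alpha
$$
satisfies $\|h-h_0\|\le\varepsilon$. Let $\Lambda$, $b_2$, $v_n$ and $G$ be as in \S\ref{sec-nondeg} for this $D$. The number $s\le1/(2\Lambda)$ will be chosen below; until then the implied constants are independent of it.

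Fix $\rho\in[N/s,2N/s]$ and let
$$
\lambda:=\big((\rho/N)^{|\alpha|}\lambda_\alpha,\ (\rho/N)^{|\alpha|}\lambda'_\alpha\big)_{|\alpha|\le D}\in\CC^k,
$$
omitting the second entries in type $\RR$. If $G(x)\ge b_2$ we put $w_n:=v_n(x)^*G(x)^{-1}\lambda$. This vanishes for $n>(\Lambda N)^2$, and
\begin{align}\label{w-bounds}
\sum_nw_nv_n(x)=\lambda,\quad|w|^2=\lambda^*G(x)^{-1}\lambda\ll s^{-2D},\quad|w_n|\ll s^{-D}N^{-1/5}.
\end{align}

For $|\mu|\le\Lambda N$ write
$$
W(\mu/\rho,\xi)=\sum_{|\alpha|\le D}W_\alpha(\xi)(\mu/\rho)^\alpha+r_\mu(\xi),
$$
so that $\|r_\mu\|\ll s^{D+1}$. Insert this in \eqref{F-def} and separate the real and imaginary parts of $a(\mu)$. By \eqref{u-def} and the first identity in \eqref{w-bounds}, the Taylor polynomials contribute exactly $h_0$. By Cauchy--Schwarz the remainders contribute a function of norm at most $|w|\,T(x)^{1/2}$, where
$$
T(x):=\frac1{S(N)}\sum_{f\in\{\Re a,\,\Im a\}}\ \sum_{n\le(\Lambda N)^2}\Big\|\sum_{|\mu|^2=n}f(\mu)e^{i\langle\mu,x\rangle}r_\mu\Big\|^2.
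$$
Orthogonality and \eqref{regular} give $\int_\TT T(x)\,dx\ll s^{2D+2}$. Hence $T(x)\ll s^{2D+2}$ outside a set of measure $b_2/2$. In view of Corollary \ref{cor-Gram}, on a set of $x$ of measure at least $b_2/2$ we have
$$
\|\FF_{x,\rho}w-h_0\|\ll s^{-D}s^{D+1}=s.
$$
We now fix $s$ so small that the left side is at most $\varepsilon$.

At least a quarter of the $\rho\in[N/s,2N/s]$ are admissible, so we have found a proportion at least $b_2/8$ of the pairs $(x,\rho)$. Next, by orthogonality,
$$
\int_\TT\EE\|\FF_{x,\rho}Z\|^2dx\ll\frac1{S(N)}\sum_{0<|\mu|<\rho}|a(\mu)|^2\frac{\rho}{\sqrt{\rho^2-|\mu|^2}}.
$$
The last factor, extended by zero to $\rho\le|\mu|$, has average at most $2$ over $[N/s,2N/s]$. The average of the right side is therefore $\ll S(2N/s)/S(N)\ll s^{-3}$. So for a suitable constant $A_0$ the pairs with $\EE\|\FF_{x,\rho}Z\|^2>A_0$ form a proportion at most $b_2/16$. We remove them and take $b_4:=b_2/16$.

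For the remaining pairs $\FF_{x,\rho}$ has operator norm at most $(2A_0)^{1/2}$, while $\|\FF_{x,\rho}w\|\ge\|h\|/2$. This bounds $|w|$ from below. The other bounds on $w$ are in \eqref{w-bounds}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Perturbing $h$ if necessary, we may assume $h\ne0$. The function $\varphi_p$ is annihilated by
$$
(1+\xi_3/t)^2\Delta-t^{-1}(1+\xi_3/t)\,\partial/\partial\xi_3+1+t^{-2},
$$
and this operator sends $h$ to a function that is $O(1/t)$ on $B_{R+1}$ together with each of its derivatives. Interior elliptic estimates give
$$
\|c\varphi_p-h\|_{C^\ell(B_R)}\ll_{h,\ell}\|c\varphi_p-h\|+1/t
$$
for all $c$ and $p$. After decreasing $\varepsilon$, we may thus assume $\varepsilon<\min(1,\|h\|/4)$ and look for our points in the open set
$$
\mathcal{G}:=\{p\in\TT\times\RR_{>0}:\|c\varphi_p-h\|<4\varepsilon\textrm{ for some }c\in\RR^\times\}.
$$

Let $s,b_4,A$ be given by Proposition \ref{prop-w}, and then let $m,\iota,\delta_1,b_3$ be given by Proposition \ref{prop-weight}. Decrease $\delta_1$ so that $\delta_1\le\frac1{100}$ and $C\delta_1\le\frac14$, with $C$ as in Proposition \ref{prop-local}. Apply Lemma \ref{lem-scale} with $X_0\asymp t^{\delta_1/6}$. For large $t$ we obtain a regular $N$ with
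$$
N\gg t^{\delta_1/30}\quad\textrm{and}\quad2N/s\le t^{\delta_1}.
$$

By Lemma \ref{lem-dioph}, a proportion at least $b_4/2$ of the pairs $(x,\rho)\in\TT\times[N/s,2N/s]$ satisfy the conclusion of Proposition \ref{prop-w} and have $\rho$ $m$-generic. Since $AN^{-1/5}\le\iota$ for large $t$, Proposition \ref{prop-weight} applies to each of them. Combining it with Proposition \ref{prop-local}, whose error term is $O(t^{-1/4})$, we see that
$$
\left(x,(t+\tau)/\rho\right)\in\mathcal{G}
$$
for a proportion at least $b_3$ of the $\tau\in[0,t^{1/4}]$. By Fubini's theorem there is a single $\tau$ for which this holds for a proportion at least $b_3b_4/2$ of the pairs $(x,\rho)$. In these coordinates hyperbolic volume is a constant multiple of $(t+\tau)^{-2}\rho\,d\rho\,dx$. We have therefore found a subset $\mathcal{G}'\subseteq\mathcal{G}$ of volume $\gg N^2/t^2$, lying at heights $y\asymp t/N$.

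Above a fixed height, $M$ contains the quotient of $\TT\times\RR_{>0}$ by the finite group $\OO^\times$, acting on $\TT$ by rotations. Remove from $\mathcal{G}'$ the points whose $x$-coordinate is within $N^{-1/2}$ of one of the finitely many points of $\TT$ with nontrivial stabilizer. This removes volume $o(N^2/t^2)$. The balls $p+\frac ytB_R$ have Euclidean radius $O(1/N)$, so for the remaining $p$ they inject into $M$.

Among the remaining points choose a maximal family whose images in $M$ are at mutual distance at least $4R/t$. The corresponding balls have disjoint images. By maximality the balls of radius $4R/t$ about these points cover a subset of $M$ of volume $\gg N^2/t^2$. Hence the family has
$$
\gg N^2t\gg t^{1+\delta_1/15}
$$
elements, and the theorem holds with $\delta=\delta_1/16$.
\qed

\subsection{Proofs of Corollaries \ref{cor-surf} and \ref{cor-link}}

It suffices to exhibit a solution $h$ on $\RR^3$ whose zero set has the required feature and keeps it under small $C^1$ perturbations on a ball. One then applies Theorem \ref{thm-main} with $\ell=1$. Such solutions are constructed in \cite{EP}, \cite{CS} and \cite{EHP}, and we recall the argument. It rests on the Lax--Malgrange theorem: a solution of $\Delta h+h=0$ near a compact set with connected complement can be approximated in $C^1$ on that set by solutions on $\RR^3$.

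For Corollary \ref{cor-surf}, let $\Omega$ be the bounded domain with boundary $\Sigma$. After an isotopy we may assume that $\Sigma$ is real analytic and that the first Dirichlet eigenvalue of $\Omega$ is $1$. The first eigenfunction is positive in $\Omega$ and extends as a solution to a neighborhood of $\bar\Omega$. Its gradient does not vanish on $\Sigma$, by Hopf's lemma. Any function close to it in $C^1$ therefore has a nodal domain whose boundary is isotopic to $\Sigma$. A small closed regular neighborhood of $\bar\Omega$ has connected complement, so the Lax--Malgrange theorem provides $h$.

For Corollary \ref{cor-link}, we may assume that $\mathcal{L}$ is real analytic. Choose two real analytic ribbons meeting transversally along $\mathcal{L}$. The Cauchy--Kovalevskaya theorem gives real solutions $h_1,h_2$ near $\mathcal{L}$ such that $h_j$ vanishes on the $j$th ribbon and has normal derivative $1$ there. Then $h_1+ih_2$ vanishes on $\mathcal{L}$ and is a submersion to $\CC$ along it. The zero set of any $C^1$-close function in a thin closed tubular neighborhood of $\mathcal{L}$ is thus isotopic to $\mathcal{L}$. That neighborhood has connected complement, and we conclude as before.
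\qed

\end{document}
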